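# Finding a 2-Optimal Tour Is PLS-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symmetric traveling salesman problem with the 2-opt neighborhood is PLS-complete, even for metric instances. Consequently TSP/$k$-opt is PLS-complete for every fixed $k\ge2$. This was previously known only for much larger $k$, and the cases $k=2,3$ were long-standing open problems. The same construction shows that, for every fixed $k\ge 2$, it is PSPACE-hard to find any $k$-optimal tour reachable from a given tour.

## 1. Introduction

A TSP instance is a complete undirected graph with integer edge lengths. A *$k$-opt move* replaces at most $k$ edges of a tour so as to obtain another tour. A tour is *$k$-optimal* if no such move shortens it. The problem TSP/$k$-opt asks for a $k$-optimal tour, found by any method. For fixed $k$ it belongs to the class PLS of Johnson, Papadimitriou and Yannakakis [9], who used 2-opt as a motivating example.

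### Previous results

**Finding a local optimum.** Krentel [10] showed that TSP/$k$-opt is PLS-complete for a very large constant $k$. Heimann, Hoang and Hougardy [4] closed a gap in his argument and proved completeness for $k\ge17$. To our knowledge the best bound is $k\geq 15$, a later refinement by the same authors. Papadimitriou [11] proved completeness for a modified Lin–Kernighan neighborhood. The cases $k=2,3$ remained open [1, 14]. Yannakakis [14] wrote that they "would require substantially new ideas."

**Following improving moves.** A problem has the *all-exp property* if, for infinitely many instances and starting solutions, every improving sequence to a local optimum has length $2^{n^{\Omega(1)}}$. Heimann, Hoang and Hougardy proved this for $k\ge5$ [4], for $k=3,4$ [5], and recently for $k=2$ [6]. Englert, Röglin and Vöcking [1] attribute to Fischer and Torenvliet the PSPACE-hardness of computing a 2-optimal tour reachable from a given tour. These results leave open whether some other algorithm can find a 2-optimal tour quickly.

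Ganian, Hoang, Komusiewicz and Morawietz [3] distinguish three tasks: finding any local optimum, finding an improving sequence to one, and following a prescribed pivoting rule. For a family of problems that includes TSP/$k$-opt, they show that all three are fixed-parameter tractable in the number of distinct weights. We show that with unrestricted weights even the easiest task is intractable, already for $k=2$, unless all of PLS is solvable in polynomial time.

### New results

**Theorem 1.** *TSP/2-opt is PLS-complete, even for metric instances.*

**Corollary 2.**

*(a) Metric TSP/$k$-opt is PLS-complete for every fixed $k\ge2$. More generally, finding a locally optimal tour is PLS-hard for every neighborhood whose local optima are 2-optimal.*

*(b) Finding a 2-optimal tour is PLS-hard for integer points in Euclidean space when the dimension is part of the input.*

Part (a) covers 2.5-opt, 3-opt, and every version of Lin–Kernighan that does not overlook an improving 2-opt move.

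**Theorem 3.** *Fix $k\ge2$ and a problem in PLS with a polynomial-time pivoting rule. Given an instance and a solution $\xi$, one can compute in polynomial time a metric TSP instance and a tour $T_\xi$ with the following property. Suppose the pivoting rule leads from $\xi$ to the local optimum $\xi^*$ in $t$ steps. Then every maximal improving $k$-opt sequence from $T_\xi$ has at least $t$ steps, and $\xi^*$ can be read off its last tour in polynomial time.*

*In particular, finding any $k$-optimal tour reachable from a given tour is PSPACE-hard.*

Theorem 3 also recovers the all-exp property for all $k\ge2$ from one construction. We do not claim that our reduction is tight in the formal sense of [12], but Theorem 3 gives both usual consequences of tightness.

### Approach

Two tour edges can be reconnected in only one way, and which way depends on the rest of the tour. A gadget therefore cannot count on a desired 2-opt move being available. In Section 2 we build gadgets that display the move they want on their free ends. If that move is unavailable, then another improving move joins these ends. This reduces a *placement problem*, which has no connectivity constraint, to TSP/2-opt. Sections 3–5 show that the placement problem is PLS-hard.

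Evaluating circuits by rapidly decreasing weights is a standard technique [10, 12]; see [13] for lexicographic objectives. The uncrossing argument in Lemma 5 is classical [2]. The circuit in Section 3 uses the idea behind hazard-free circuits [7, 8].

### Conventions

We maximize rewards. Subtracting all edge rewards from a large constant gives an equivalent metric minimization instance.

We specify objectives as lists $f_1,\dots,f_q$ of integer-valued functions, compared lexicographically. If $|f_i|\le B$ on all solutions, this is the order given by $\sum_i(2B+1)^{q-i}f_i$. All resulting numbers will have polynomial bit length. We write $[A]$ for the indicator of a statement $A$.

If $a\to a'$ and $b\to b'$ are disjoint edges of a directed tour, replacing them by $ab$ and $a'b'$ is a 2-opt move. We call this *exchanging* the two edges. Equivalently, a 2-opt move reverses a segment of the tour.

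## 2. From placement to 2-opt

A *placement instance* consists of

- a set of *slots*, partitioned into pairs called *wires*;
- a set of *pebbles*;
- a function $J_{st}:\{0,1\}^2\to\mathbb Z$ for each wire $st$;
- an integer $w(p,s,a)\ge0$ for each pebble $p$, slot $s$ and $a\in\{0,1\}$.

We assume there is at least one wire and one pebble. A *state* gives each slot $s$ a *spin* $\sigma_s\in\{0,1\}$ and puts some of the pebbles on distinct slots. Its value is
$$\sum_{\text{wires }st}J_{st}(\sigma_s,\sigma_t)+\sum_{p\text{ on }s}w(p,s,\sigma_s).$$

There are two kinds of moves. One flips a spin. The other moves a pebble $p$, placed or not, to a slot $s$; the previous occupant of $s$, if any, becomes unplaced. A state is *locally optimal* if no move increases its value.

**Proposition 4.** *From a placement instance one can construct in polynomial time a TSP instance with a class of* structured *tours. Each structured tour determines a state in polynomial time, and the following hold.*

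*(a) Every 2-optimal tour is structured, and its state is locally optimal.*

*(b) For every state, a structured tour with that state can be found in polynomial time.*

*(c) Let $T$ be structured and let $T'$ be at least as good as $T$. Then $T'$ is structured, and the value of its state is at least that of $T$. If $T'$ arises from $T$ by a $k$-opt move, at most $k$ pebbles leave their slots.*

We need a gadget that transmits a label from one end of a path to the other. For $i,j\in\{0,\dots,m-1\}$ put $D(i,j)=|i-j|\,(m-|i-j|)$.

**Lemma 5.** *Let $m\ge4$ and let $v_1,\dots,v_m$ be an ordering of $\{0,\dots,m-1\}$. Suppose that $\sum_{i<m}D(v_i,v_{i+1})$ cannot be decreased by reversing a segment that avoids $v_1$. Then $v_m\equiv v_1\pm1\pmod m$.*

*Proof.* Draw the points as a regular polygon. Suppose four points cut the boundary into consecutive arcs with $\alpha,\beta,\gamma,\delta$ sides. The total $D$-length of the two diagonals of their quadrilateral exceeds that of one pair of opposite sides by $2\alpha\gamma$, and that of the other pair by $2\beta\delta$. A crossing could therefore be removed by an improving reversal, so the path has no crossing.

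By induction, $\{v_1,\dots,v_i\}$ is an arc having $v_i$ as an end, and $v_{i+1}$ is an end of the complementary arc. Otherwise there would be unvisited points on both sides of $v_iv_{i+1}$, forcing a later crossing.

Suppose some path edge is not a polygon side, and let $v_iv_{i+1}$ be the last such edge. Then $v_{i+1},\dots,v_m$ traverses the complementary arc from one end to the other. The point $v_i$ is adjacent on the polygon to an end of this arc, which must be $v_m$. Reversing $v_{i+1},\dots,v_m$ replaces a chord by a side and decreases the sum, a contradiction. So the path follows the polygon. ∎

*Proof of Proposition 4.*

**Cities.** Each slot $s$ has a *cluster* $K_s=\{s^0,s^1\}$ of two *slot cities*. Give the slot cities distinct labels $\lambda(c)\in\{1,\dots,L\}$, and give all other cities the label $0$. Write $w(p,\lambda(s^a))=w(p,s,a)$ and $w(p,0)=0$.

Let $m=5(L+1)$. Each pebble $p$ has two clusters, a *foot* $A_p$ and a *head* $B_p$. Each consists of $m$ cities indexed by $0,\dots,m-1$. City $i$ of a head *shows* the unique $\lambda\in\{0,\dots,L\}$ with $i\in5\lambda+\{-2,\dots,2\}$ modulo $m$.

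The *units* are the sets $K_s\cup K_t$ for wires $st$ and the sets $A_p\cup B_p$ for pebbles $p$.

Call an edge *promising* if one end lies in a head $B_p$, showing $\lambda$ say, and the other end is either

- a slot city with label $\kappa$, where $w(p,\kappa)>w(p,\lambda)$; or
- a city of another head $B_q$ showing $\kappa\ne0$, where $w(p,\kappa)>w(p,\lambda)+w(q,\kappa)$.

An end of an edge is *aligned* if it is city $5\lambda(c)$ of a foot, where $c$ is the other end.

**Rewards.** We maximize $(r_1,\dots,r_8)$ lexicographically. Each component is a sum over tour edges, and unspecified rewards are zero.

| | Reward of an edge |
|---|---|
| $r_1$ | $1$ inside a cluster |
| $r_2$ | $1$ between the two clusters of a unit |
| $r_3$ | $J_{st}(1-a,1-b)$ on $s^at^b$ for a wire $st$; and $w(p,s,a)$ between $s^a$ and $A_p$ |
| $r_4$ | between different units: the number of aligned ends, plus $2$ if the edge joins a foot to a slot city |
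| $r_5$ | $-D(i,j)$ between cities $i,j$ of one foot |
| $r_6$ | $1$ between cities of $A_p$ and $B_p$ with the same index |
| $r_7$ | $-D(i,j)$ between cities $i,j$ of one head |
| $r_8$ | $1$ on promising edges |

A tour is *structured* if it visits each cluster and each unit consecutively. Each cluster then has an *inner end*, adjacent to the other cluster of its unit, and an *outer end*. The tour edges between units are called *links*.

The state of a structured tour is defined as follows. The outer end of $K_s$ is $s^{\sigma_s}$, and $p$ is on $s$ if a link joins $A_p$ to $K_s$. The value of this state is exactly $r_3$.

For (b), write down each wire unit with the desired outer ends, attach the pebbles on its slots by their feet, and concatenate these paths and the remaining pebble units.

For (c), note that the structured tours are exactly those maximizing $(r_1,r_2)$. Also, every pebble that leaves its slot loses its own link to that slot.

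It remains to prove (a). Fix a 2-optimal tour and direct it.

**Step 1: the tour is structured.** If the tour leaves a cluster twice, exchanging two leaving edges increases $r_1$. So each cluster is consecutive. If the two clusters of a unit are not adjacent, exchanging their leaving edges increases $r_2$ and does not decrease $r_1$.

**Step 2: the outer end of $B_p$ shows $\lambda(c)$, where $c$ is the city linked to $A_p$.** Reversals within a foot preserve $r_1,r_2,r_3$. Such a reversal can make any city of $A_p$ the outer end. It does not affect whether $c$ is aligned, because all foot cities have label $0$. By $r_4$, the outer end of $A_p$ therefore has index $5\lambda(c)$.

Reversals in $A_p$ that avoid its outer end also preserve $r_4$. By $r_5$ and Lemma 5, the inner end of $A_p$ has index $5\lambda(c)\pm1$ modulo $m$.

Reversals within a head preserve $r_1,\dots,r_5$. By $r_6$, the inner ends of $A_p$ and $B_p$ have the same index. Reversals in $B_p$ that avoid its inner end also preserve $r_6$. By $r_7$ and Lemma 5, the outer end of $B_p$ has index within $2$ of $5\lambda(c)$ modulo $m$.

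**Step 3: no spin flip improves the state.** Reversing $K_s$ flips $\sigma_s$, changes nothing else in the state, and preserves $r_1,r_2$.

**Step 4: no pebble move improves the state.** Each unit has two outer ends. One is its *entry* and the other its *exit*; call this the *type* of the end. Exchanging the links at two ends of the same type joins these ends to each other, joins their former neighbors to each other, and gives a structured tour.

Let $\tau(p)$ be the outer end of $B_p$. For a slot $s$, let $\tau(s)=\tau(q)$ if $s$ holds a pebble $q$, and let $\tau(s)$ be the outer end of $K_s$ if $s$ is empty. In both cases $\tau(s)$ has the same type as the outer end of $K_s$. The type of $\tau(p)$ is opposite to that of the outer end of $A_p$.

By Step 2, if moving $p$ to $s$ is improving, then $\tau(p)\tau(s)$ is promising. Conversely, every promising link equals $\tau(p)\tau(s)$ for some improving move of a pebble $p$ to a slot $s$. Suppose an improving pebble move exists.

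*Case 1: for some improving move of $p$ to $s$, the ends $\tau(p)$ and $\tau(s)$ have opposite types.* Then the outer ends of $A_p$ and $K_s$ have the same type. Exchange their links. This puts $p$ on $s$. The second new link has nonnegative $r_3$-reward, since $w\ge0$. So $r_3$ increases by at least the gain of the pebble move, a contradiction.

*Case 2: for every improving move, the two ends have the same type.* A link joins ends of opposite types, so no link is promising. Choose an improving move of $p$ to $s$, and exchange the links $\tau(p)c$ and $\tau(s)c'$. Neither joins a foot to a slot city, so $r_3$ does not decrease.

If $cc'$ joins a foot to a slot city, then $r_4$ gains $2$ and loses at most $1$. Otherwise, any foot city among $c,c'$ is linked to a city of label $0$ both before and after the exchange. Then $r_3,\dots,r_7$ are unchanged and $r_8$ increases. Either way the tour improves, a contradiction. ∎

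## 3. A normal form for PLS

Fix an instance of a problem in PLS and a polynomial-time pivoting rule. Encode the solutions as binary words of a common length $b$. Each word begins with the objective value, shifted and if necessary negated so that better solutions are lexicographically larger.

This gives a polynomial-time recognizable set $\mathcal S\subseteq\{0,1\}^b$, a known element $\xi^\circ\in\mathcal S$, and a polynomial-time map $N:\mathcal S\to\mathcal S$. We have $N(\xi)=\xi$ if $\xi$ is locally optimal, and $N(\xi)>\xi$ lexicographically otherwise.

We break each step of $N$ into single-bit flips. The direction of each flip will be determined by the bits to its left.

**Lemma 6.** *For $n=3b+2$ there are a set $X\subseteq\{0,1\}^n$, a map $j:X\to\{0,\dots,n\}$, an encoding $\iota:\mathcal S\to X$, and Boolean functions $\pi_1,\dots,\pi_n$, all computable in polynomial time, with the following properties. For $j(x)\ge1$, let $x^+$ be $x$ with bit $j(x)$ flipped.*

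*(a) $\pi_i(x)$ depends only on $x_1,\dots,x_{i-1}$.*

*(b) If $j(x)=i\ge1$, then $x_i\ne\pi_i(x)$ and $x^+\in X$.*

*(c) $j(x)=0$ if and only if $x=\iota(\xi)$ for a locally optimal $\xi$.*

*(d) If $N(\xi)\ne\xi$, iterating $x\mapsto x^+$ leads from $\iota(\xi)$ to $\iota(N(\xi))$.*

*Proof.* Encode the *digits* $0<*<1$ by $00,10,11$. Raising or lowering a digit by one step flips one bit upward or downward, respectively. Consider words $(u,c,y)$, where $u$ has $b$ digits, $c$ is one digit, and $y$ has $b$ ordinary bits.

Let $\pi_i=0$ if some digit lying entirely to the left of bit $i$ equals $*$, and let $\pi_i=1$ otherwise. Thus (b) permits lowering a digit or bit when an earlier digit is $*$, and raising it otherwise.

Put $\iota(\xi)=(\xi,1,0^b)$. The set $X$ consists of the words $\iota(\xi)$ with $\xi$ locally optimal, for which $j=0$, and of the four families below. In each family we describe $x^+$, which defines $j(x)$. Throughout, $\xi,\eta\in\mathcal S$.

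- **A.** $(\xi,1,y)$, where $N(\xi)\ne\xi$ and $y\le N(\xi)$ coordinatewise. If $y\ne N(\xi)$, raise the first bit where they differ. Otherwise raise the first digit where $\xi$ and $N(\xi)$ differ, entering B.
- **B.** $(u,c,\eta)$, where for some $i$ the word $u$ agrees with $\eta$ before position $i$, and $u_i=*$, $\eta_i=1$. If a later digit of $(u,c)$ is nonzero, lower the first such digit. Otherwise raise $u_i$, entering C.
- **C.** $(u,0,\eta)$, where $u$ is a prefix of $\eta$ followed by zeros. If $u\ne\eta$, raise the first digit where they differ, entering B. Otherwise raise $c$, entering D.
- **D.** $(\eta,*,y)$, with $y$ arbitrary. If $y\ne0^b$, lower its first nonzero bit. Otherwise raise $c$, reaching $\iota(\eta)$.

The families are disjoint: $u$ contains $*$ only in B, and $c$ distinguishes the other three. Every listed step is permitted and stays in $X$. Starting from $\iota(\xi)$, family A writes $\eta=N(\xi)$ into $y$. Families B and C then extend the agreement of $u$ with $\eta$ until $u=\eta$, and D erases $y$. ∎

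Put $x^\circ=\iota(\xi^\circ)$ and $F_0(x)=[x\in X]$. For $i\ge1$, let $F_i(x)=1$ if and only if one of the two words $x'$ agreeing with $x$ outside position $i$ satisfies $x'\in X$ and $j(x')=i$. Then $F_i$ does not depend on $x_i$, and
$$F_i(x)=1\ \Rightarrow\ x\in X,\qquad\qquad x\in X\ \Rightarrow\ F_{j(x)}(x)=1.\tag{1}$$

**The certificate circuit.** Fix $k\ge2$; for Theorem 1, take $k=2$. We build a polynomial-size circuit of AND and OR gates on the $2n$ literals $x_i,\neg x_i$.

- Each literal feeds a chain of $k+1$ one-input AND gates, called *buffers*.
- For $0\le i\le n$, a separate subcircuit $C_i$ computes $F_i$ from the last buffers of the literals $x_l,\neg x_l$ with $l\ne i$. Negations are eliminated by De Morgan's laws. We make the output of $C_i$ an AND gate whose inputs include a gate $x_l\vee\neg x_l$ for every $l\ne i$.
- The *root* is the OR of the outputs of $C_0,\dots,C_n$.

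Delete all gates with no path to the root.

The placement instance will maintain a proof in this circuit that $x\in X$. A proof locks the literals it uses. To flip $x_i$, the instance first builds a proof through $C_i$ and then dismantles the old proof, which releases $x_i$.

## 4. The placement instance

### Slots and pebbles

The slots are the vertices of a collection of trees, each directed toward its sink. Each slot is a *motor* (M), a *sensor* (R), a *provider* (P) or a *consumer* (Q). Every arc has exactly one motor endpoint. Each wire pairs either a sensor with a motor, or a provider with a consumer. A wire of the second kind is a *lock*.

Every slot $v$ that has a predecessor owns a pebble $p_v$. This pebble is *properly placed* if either

- it is on $v$, in which case it is *at home*; or
- it is on a predecessor $u$ of $v$, with $\sigma_u=1$ in case $u$ is a consumer.

The *level* of a slot $v$ is
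$$\ell(v)=\begin{cases}0&\text{if $v$ holds its own pebble},\\2&\text{if $v$ holds its successor's pebble, properly placed},\\1&\text{otherwise.}\end{cases}$$

### Trees

We write directed paths as words in M, R, P, Q.

**Bit trees.** Variable $x_i$ has a path MPMRMPM, with slots numbered $0,\dots,6$. In any state we define $x_i=[\ell(3)\ge1]$. Slot $5$ is the provider of the literal $x_i$. Slot $1$ is the provider of $\neg x_i$ and is called *negative*. All other providers in the instance are *positive*. Put $a(t)=2-\ell(t)$ for a negative provider $t$, and $a(t)=\ell(t)$ for a positive one.

**Gate trees.** Consider a non-root gate with $r$ inputs and fan-out $f$. For an AND gate, use the path $\mathrm M(\mathrm{QM})^r(\mathrm{PM})^f$. For an OR gate, use $r$ paths MQM, called *legs*, and one path $(\mathrm{PM})^f$. The last slot of every leg has the first slot of this path as its successor.

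**Root tree.** Use $n+1$ legs MQM, one for each $C_i$. Their last slots $e_0,\dots,e_n$ have a common successor $z$, which is a sensor. Put $\zeta=[\ell(z)\ge1]$.

For each edge of the certificate circuit, a lock joins one provider of its tail to one consumer of its head.

**Signal trees.** Each sensor has a *reading*, which is a specified Boolean function of its level. The *command* of a motor is the reading of the sensor wired to it. The sensors introduced so far read $x_1,\dots,x_n$ and $\zeta$. We compute commands from these values by circuits made of the following trees, whose behavior is verified in Lemma 10.

- A *constant* is an isolated sensor with a constant reading.
- A *splitter* is a path RMR. Its input is the command of its motor. Its outputs are the readings $[\ell=2]$ of its first sensor and $[\ell=1]$ of its last.
- A *conjunction* of $\alpha$ and $\beta$ is a path MRM whose motors have commands $\alpha$ and $\neg\beta$, in this order. Its output is the reading $[\ell=1]$.

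A negation is implemented by complementing a reading. Any unused sensor is wired to a new isolated motor.

To specify the commands, put $j^*=j(x)$ if $x\in X$ and at least one of $\zeta=1$ and $x=x^\circ$ holds. Put $j^*=\bot$ otherwise. We build polynomial-size circuits of signal trees for the following commands.

| Motors | Intended command |
|---|---|
| bit tree of $x_i$ | $d_i:=\pi_i(x)$ if $\zeta=1$, and $d_i:=x_i^\circ$ if $\zeta=0$ |
| buffers of $x_i$ and of $\neg x_i$ | $[j^*\notin\{i,\bot\}]$ |
| gates of $C_i$, and leg $i$ of the root | $[j^*=i]$ |

The circuit for $d_i$ reads only $\zeta,x_1,\dots,x_{i-1}$.

### The objective

We use two orderings of the trees.

- In the *lock order*, the provider of each lock lies in an earlier tree than its consumer. Such an order exists because the certificate circuit is acyclic.
- In the *signal order*, each sensor other than $z$ lies in an earlier tree than the motor wired to it. Such an order exists because $d_i$ reads only $\zeta$ and earlier bits, and $z$ is the only sensor in the gate and root trees.

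The objective is the following lexicographic list of *rules*. A logical condition has value $1$ if it holds and $0$ otherwise.

1. Go through the trees in lock order. For the current tree, first list for each of its consumers $s$, with provider $t$, the rules
   - **(H1)** $\sigma_t=1\Rightarrow a(t)\ge1$;
   - **(H2)** $\sigma_s=1\Rightarrow\sigma_t=1$.

   Then list for each of its pebbles $p_v$, taking predecessors before successors, the rule
   - **(H3)** $p_v$ is properly placed.
2. List the rule **(Z)**, with value $\zeta$.
3. Go through the trees in signal order. For each motor $c$, wired to the sensor $r$, list
   - **(S1)** $\sigma_r$ equals the reading of $r$;
   - **(S2)** $\sigma_c=\sigma_r$;
   - **(S3)** the number $(2\sigma_c-1)\,\ell(c)$.
4. For each lock, with provider $t$ and consumer $s$, list
   - **(L1)** $\sigma_t=[a(t)=2]$;
   - **(L2)** $\sigma_s=[\ell(s)\ge1]$.

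**Lemma 7.** *This objective defines a placement instance, computable in polynomial time.*

*Proof.* Rules (H2) and (S2) depend only on the spins of one wire. Every other rule is a sum of terms, each depending only on the spin and occupant of one slot. After weighting the rules by powers of $5$, let $g_s(\sigma_s,\text{occupant})$ be the total of these terms at $s$. Absorb $g_s(\sigma_s,\text{empty})$ into the function $J$ of the wire containing $s$, and set
$$w(p,s,\sigma_s)=g_s(\sigma_s,p)-g_s(\sigma_s,\text{empty}).$$

We must check that $w\ge0$. An improperly placed pebble affects no rule, so its weight is $0$. A properly placed pebble gains its own rule (H3). Every other rule it affects comes later; for (H1), this holds because that rule is listed with the consumer's tree. So its weight is positive. ∎

## 5. Local optima of the placement instance

Call a state *feasible* if it satisfies all rules (H1), (H2) and (H3).

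**Lemma 8.** *Every locally optimal state is feasible.*

*Proof.* If (H1) fails, set $\sigma_t=0$. If (H2) fails, set $\sigma_s=0$. In each case the rule is repaired and only later rules are otherwise affected.

If (H3) fails for $p_v$, move $p_v$ home. If this evicts a properly placed pebble, it is the pebble of the successor of $v$, whose rule (H3) comes later. The only level that changes is $\ell(v)$, and all rules involving it come later too. ∎

In a feasible state, $\ell(v)=1$ means that $v$ is empty. Moreover, for every slot $v$ that has a predecessor,
$$\ell(v)\ge1\iff\text{some predecessor of $v$ has level }2.\tag{2}$$
Hence, in a tree that is a path, the levels are $2,\dots,2,1,0,\dots,0$. We call the position of the empty slot, counted from $0$, the *hole*.

A literal is *raised* if its provider $t$ has $a(t)\ge1$. A non-root gate is *raised* if its first provider has level at least $1$.

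**Lemma 9.** *In a feasible state, a raised AND gate has all its inputs raised, and a raised OR gate has a raised input. Every raised literal or gate is true under $x$. If $p_z$ is on $e_i$, then the output of $C_i$ is raised. In particular, $\zeta=1$ implies $x\in X$.*

*Proof.* If $x_i$ is raised, the hole of its bit tree is at least $5$. If $\neg x_i$ is raised, the hole is at most $1$. So raised literals are true.

Suppose a consumer $s$ has level $2$, and let $t$ be its provider. Then $\sigma_s=1$, so $\sigma_t=1$ by (H2) and $a(t)\ge1$ by (H1). By (2), the literal or gate containing $t$ is raised.

Also by (2), all consumers of a raised AND gate have level $2$, and some consumer of a raised OR gate has level $2$. If $p_z$ is on $e_i$, the consumer of leg $i$ has level $2$. The claims follow by induction over the circuit and by (1). ∎

For the rest of this section, fix a locally optimal state.

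**Lemma 10.**

*(a) The spin of every motor equals its command.*

*(b) Every lock, with provider $t$ and consumer $s$, satisfies*
$$\sigma_s=\sigma_t\wedge[\ell(s)\ge1],\qquad\sigma_t=\sigma_s\vee[a(t)=2].$$

*(c) Let $u\to v$ be an arc with $v\ne z$, and let $c$ be its motor endpoint.*

- *If $c$ has command $1$ and $(\ell(u),\ell(v))=(1,0)$, then $u$ is a consumer with spin $0$ or a negative provider with spin $1$.*
- *If $c$ has command $0$ and $(\ell(u),\ell(v))=(2,1)$, then $v$ is a positive provider with spin $1$.*

*(d) All motors of the bit, gate and root trees have their intended commands.*

*Proof.* (a) The spin of a sensor occurs only in its rules (S1) and (S2), so (S1) holds. The spin of a motor occurs only in its rules (S2) and (S3), so (S2) holds.

(b) If $\sigma_t=0$, then $\sigma_s=0$ by (H2). If $\sigma_t=1$, then setting $\sigma_s=[\ell(s)\ge1]$ preserves feasibility and all levels, and can affect only (L2). So (L2) holds. This proves the first equation.

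If $\sigma_s=1$, then $\sigma_t=1$ by (H2). If $\sigma_s=0$, then setting $\sigma_t=[a(t)=2]$ preserves feasibility and can affect only (L1). This proves the second equation.

(c) In the first case move $p_v$ from $v$ to $u$, which raises both levels by one. In the second case move it from $u$ to $v$, which lowers both levels by one. Outside the listed exceptions, the new state is feasible.

Rule (Z) is unchanged, and by (a) the rule (S3) of $c$ improves. The level of the other endpoint can affect only one further rule. This is either (L1), (L2), or the rule (S1) of a motor in a later tree of the signal order. It comes after the rule (S3) of $c$, so the move would be improving.

(d) Signal trees contain no providers or consumers, so (c) has no exceptions there. In a splitter, command $1$ forces the hole to be $2$, and command $0$ forces it to be $0$. Both outputs therefore equal the input.

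In a conjunction, hole $0$ requires $\alpha=0$, hole $2$ requires $\beta=0$, and hole $1$ requires $\alpha=\beta=1$. So the output is $\alpha\wedge\beta$. Now use induction over the circuits computing the commands. ∎

A non-root gate or root leg is *on* or *off* according to the common command of its motors. It is *idle* if all its consumers have spin $0$. A literal or non-root gate *grants* if all its providers have spin $1$.

**Lemma 11.**

*(a) Every true literal grants. If the first buffers of $x_i$ and $\neg x_i$ are both idle, then $x_i=d_i$.*

*(b) An AND gate grants if it is on and all its inputs grant. A non-root OR gate grants if it is on and some input grants. If leg $i$ of the root is on and the output of $C_i$ grants, then $\ell(e_i)\ge1$.*

*(c) A non-root gate is idle if it is off and all consumers locked to its providers have spin $0$. A root leg is idle if it is off and does not hold $p_z$.*

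*Proof.* (a) Let $h$ be the hole of the bit tree. By Lemma 10(c), one of the following holds:

- $h=6d_i$;
- $h=1$ and slot $1$ has spin $1$;
- $h=5$ and slot $5$ has spin $1$.

In the first case $x_i=d_i$, and the provider of the true literal has $a=2$. It has spin $1$ by Lemma 10(b). In the other two cases the provider of the true literal has spin $1$ and $a=1$. By Lemma 10(b) its consumer has spin $1$, so the corresponding buffer is not idle.

(b) Choose a source-to-sink path in the gate tree all of whose consumers belong to granting inputs. Its source has level at least $1$. Suppose a slot $u$ on the path has level at least $1$ and its successor has level $0$. Then $\ell(u)=1$, and Lemma 10(c) shows that $u$ is a consumer with spin $0$. This contradicts Lemma 10(b), because the provider of $u$ has spin $1$.

So all slots on the path have level at least $1$. Each provider of the gate lies on the path and is the only predecessor of its successor. It therefore has level $2$ by (2), and spin $1$ by Lemma 10(b). The same induction along a root leg gives $\ell(e_i)\ge1$.

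(c) Suppose a pebble $p_v$ owned by a slot of this gate or leg is away from home. Choose $v$ as close to the sink as possible. Then $v$ is empty, so the arc from the slot holding $p_v$ to $v$ has levels $(2,1)$. By Lemma 10(c), $v$ is a provider with spin $1$. A root leg has no providers. In a gate, $a(v)=1$ and the consumer of $v$ has spin $0$, which contradicts Lemma 10(b).

So all these pebbles are at home. Every consumer of the gate or leg has level $0$, and hence spin $0$ by Lemma 10(b). ∎

**Proposition 12.** *Every locally optimal state satisfies $x\in X$ and $j(x)=0$.*

*Proof.* Suppose first that $j^*=\bot$. We know that $\zeta=1$ implies $x\in X$, and that $x^\circ\in X$. So $\zeta=0$ and $x\ne x^\circ$. All non-root gates and root legs are off, and $p_z$ is at home. Applying Lemma 11(c) from the root downward shows that they are all idle. Lemma 11(a) now gives $x_i=d_i=x_i^\circ$ for all $i$, a contradiction.

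Hence $x\in X$ and $j^*=j(x)$. Call this index $i$. The gates of $C_i$, the buffers feeding them, and leg $i$ of the root are on. By Lemma 11(a), Lemma 11(b) and induction, every true gate among them grants. Since $F_i(x)=1$ by (1), we obtain $\ell(e_i)\ge1$.

We claim that $p_z$ is on $e_i$. Otherwise $e_i$ is empty, and moving $p_z$ there preserves feasibility. If $p_z$ was at home, this improves (Z). If it was on $e_l$ with $l\ne i$, the move lowers the level of the motor $e_l$, which has spin $0$, and raises that of the motor $e_i$, which has spin $1$. This improves two rules (S3) and changes no others. Both cases contradict local optimality. So the claim holds, and $\zeta=1$.

Suppose finally that $i\ge1$. Every root leg other than leg $i$ is off and does not hold $p_z$, so it is idle. By Lemma 11(c) and induction, all gates of every $C_l$ with $l\ne i$ are idle. The buffers of $x_i$ and $\neg x_i$ are off, and their chains feed only these subcircuits, so they are idle too. Lemma 11(a) gives $x_i=d_i=\pi_i(x)$. This contradicts Lemma 6(b), so $i=0$. ∎

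## 6. Proofs of the main results

*Proof of Theorem 1.* Membership in PLS is standard. Given an instance of any problem in PLS, build the placement instance of Section 4 and apply Proposition 4. Convert the rewards into metric lengths. By Proposition 4(a), every 2-optimal tour determines a locally optimal state. By Proposition 12 and Lemma 6(c), the word $x$ of this state is $\iota(\xi)=(\xi,1,0^b)$ for a local optimum $\xi$ of the original instance. The construction and the decoding take polynomial time. Tours that do not decode to a solution are mapped to $\xi^\circ$. ∎

*Proof of Corollary 2.* For (a), the same reduction applies, because the local optima in question are 2-optimal.

For (b), suppose there are $\nu$ cities, and shift the combined integer rewards $r(uv)$ into an interval $[0,W]$ with $W\ge1$. Put $\Lambda=W+\nu W^2$. Map city $u$ to the point of $\mathbb Z^\nu$ with coordinate $\Lambda$ at position $u$ and coordinate $r(uv)$ at each position $v\ne u$.

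The squared distance between the points of $u$ and $v$ is $2(\Lambda-r(uv))^2+\theta$, where $0\le\theta\le\nu W^2$. Their distance therefore exceeds $\sqrt2\,(\Lambda-r(uv))$ by an amount between $0$ and $1/(2\sqrt2)$. A 2-opt move that increases the reward shortens the Euclidean tour by at least $\sqrt2-1/\sqrt2>0$. So every 2-optimal Euclidean tour is 2-optimal for the rewards. ∎

*Proof of Theorem 3.* Use the same construction, with chains of $k+1$ buffers.

**The starting tour.** Let $x=\iota(\xi)$, and put the hole of bit tree $i$ at $6x_i$. For each true gate, including the root, choose a source-to-sink path that uses only consumers of true inputs. Shift each pebble owned by a slot of that path to the preceding slot of the path. Put all remaining pebbles at home. Give both spins of each lock the truth value of the literal or gate containing its provider, and choose the other spins arbitrarily.

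This state is feasible and has $\zeta=1$. Let $T_\xi$ be a corresponding tour, given by Proposition 4(b). The rules (H1), (H2), (H3) and (Z) form an initial segment of the objective and all have their maximum values. By Proposition 4(c), every tour in an improving sequence from $T_\xi$ is structured and has a feasible state with $\zeta=1$.

**One move.** Consider a $k$-opt move in such a sequence that changes the word from $x$ to $x'$. Before the move, $p_z$ is on some $e_i$. By Lemma 9, the output of $C_i$ is raised and $F_i(x)=1$.

Let $l\ne i$. The gate $x_l\vee\neg x_l$ of $C_i$ is raised, and hence so are all $k+1$ buffers of the true literal of $x_l$. If $x'_l\ne x_l$, none of these buffers is raised after the move, again by Lemma 9. Then the pebbles of their $k+1$ first providers have all left their slots and gone home. This contradicts Proposition 4(c).

So $x'$ agrees with $x$ outside position $i$. Since $F_i(x)=1$, one of the following holds:
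$$x'=x,\qquad x'=x^+,\qquad x=(x')^+.$$
Thus the move preserves the terminal word reached by iterating $x\mapsto x^+$. It changes the number of iterations needed to reach that word by at most one.

**Conclusion.** By Lemma 6, the terminal word reached from $\iota(\xi)$ is $\iota(\xi^*)$, and reaching it takes at least $t$ iterations. The last tour of a maximal improving sequence is 2-optimal, so its word is terminal by Propositions 4(a) and 12. That word is therefore $\iota(\xi^*)$, and the sequence has at least $t$ moves.

For PSPACE-hardness, take a deterministic polynomial-space machine whose halting configurations are fixed points. Let the solutions be pairs consisting of a binary clock and a configuration. The objective is the clock. The only move advances the machine and the clock by one step, until the clock reaches a bound exceeding the number of configurations. The local optimum reached from the initial configuration at time $0$ reveals whether the machine accepts. Here $t$ is exponential, which also gives the all-exp property. ∎
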